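\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,mathrsfs}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{asp}{Assumption}
\numberwithin{equation}{section}
\allowdisplaybreaks
\begin{document}
\title[Boundary limits of superdiffusions]
{Boundary Limits of Superdiffusions in Lipschitz Domains: Every Solution of $Lu=\psi(u)$ is $\sigma$-Moderate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $L$ be the generator of a reversible diffusion, let $D$ be a bounded Lipschitz domain, and let $\psi$ be a convex function with $\psi(0)=0$ whose growth indices at infinity lie in $(1,\infty)$.
We prove that every non-negative solution of $Lu=\psi(u)$ in $D$ is an increasing limit of solutions that have harmonic majorants.
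This answers the classification question of Dynkin and Kuznetsov for general nonlinearities and non-smooth domains; Mselati, Dynkin and Marcus had settled it for pure powers in smooth domains.
When $\psi\geq0$, it follows that a solution is determined by its fine trace, and we obtain an energy criterion for removable boundary sets.
For a critical or subcritical superdiffusion, the result says that every limit of non-negative linear functionals of the exit measures is an increasing limit of terminal values of uniformly integrable first moment martingales.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
Let $d\geq2$, let $D\subset\mathbb R^d$ be a bounded Lipschitz domain, and put $\delta(x):=\operatorname{dist}(x,\partial D)$.
Let $\xi=\{(\xi_t)_{t\ge0};(\Pi_x)\}$ be a diffusion with generator
\[
 L=\varphi^{-1}\nabla\cdot(\varphi A\nabla),
\]
where $\varphi>0$ is a smooth function and $A$ is a smooth field of symmetric positive definite matrices on $\mathbb R^d$.
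Brownian motion and the Ornstein-Uhlenbeck (OU) process are examples.
A function $h$ is called \emph{harmonic} if $Lh=0$.
A \emph{branching mechanism} is a function
\begin{equation}\label{eq:bm}
 \psi(\lambda)=-\alpha\lambda+\rho\lambda^2+\int_{(0,\infty)}(e^{-\lambda y}-1+\lambda y)\,\pi(dy),\quad\lambda\geq0,
\end{equation}
with $\alpha\in\mathbb R$, $\rho\geq0$ and $\int(y\wedge y^2)\pi(dy)<\infty$.

Limit theorems for the $(\xi,\psi)$-superprocess $X$ are built on first moment martingales, obtained by integrating against $X$ a solution of the linear equation for the mean.
In the work of Ren, Song, Sun and Zhao \cite{RSSZ,RSSZ2} on super-OU processes with infinite variance, the limits of these martingales give both the law of large numbers and the centering in the stable central limit theorem.
They play the same role under second moment conditions \cite{RSZ,Yang}.
It is natural to ask whether such martingales account for \emph{all} limits of linear functionals, and to ask this, in the spirit of \cite[Section 1.3]{RSSZ}, for general motions and branching mechanisms.
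The answer is not automatic.
If the $L\log L$ condition fails, the total mass martingale tends to $0$, although a different normalization of the total mass has a non-degenerate limit \cite{Grey}.

We study this question with the passage of time replaced by the approach to $\partial D$.
There is then a martingale for every finite measure on $\partial D$, and the question is a classical one.
Fix smooth domains $D_n\uparrow D$ with $\overline{D_n}\subset D_{n+1}$, and let $X_{D_n}$ be the exit measure of $X$ from $D_n$.
If $X_{D_n}(f_n)\to Z$ for some functions $f_n\geq0$, then $u(x)=-\log\mathbb P_{\delta_x}[e^{-Z}]$ satisfies
\begin{equation}\label{eq:main}
 Lu=\psi(u)\quad\text{in }D,
\end{equation}
and every non-negative solution arises in this way; see \cite{Dyn98,Dyn02} and Subsection \ref{sec:prob}.
From now on a \emph{solution} is a non-negative $C^2$ solution of \eqref{eq:main}.
A solution is \emph{moderate} if it has a harmonic majorant, and \emph{$\sigma$-moderate} if it is an increasing limit of moderate solutions.
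Moderate solutions correspond to uniformly integrable martingales.
So we are asking whether every solution is $\sigma$-moderate.

This question comes from the program of classifying solutions by their boundary behavior.
Le Gall \cite{LG97} classified the solutions of $\Delta u=u^2$ in smooth planar domains, and Marcus and V\'eron \cite{MV98} treated all subcritical powers.
For supercritical powers, Dynkin and Kuznetsov \cite{DK98} introduced the fine trace and showed that it classifies the $\sigma$-moderate solutions.
Whether other solutions exist became the main open problem of the theory; see the epilogue of \cite{Dyn02}.
For $\Delta u=u^q$ in smooth domains, the answer is no.
This was proved by Mselati \cite{Mse} for $q=2$, by Dynkin \cite{Dyn04} for $1<q\leq2$, and by Marcus \cite{Mar12} for all $q>1$.
All three proofs rely on sharp capacitary estimates for power nonlinearities.

Less is known outside this setting.
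For powers, Marcus and V\'eron studied Lipschitz domains in the subcritical case \cite{MV11} and dihedral domains in the supercritical case \cite{MV16}.
The work closest to ours is that of Ancona and Marcus \cite{AM}, who consider general absorption terms in Lipschitz domains.
They characterize the boundary measures of moderate solutions, give a capacity criterion for a conditional form of removability, and prove a result relating arbitrary solutions to moderate ones.
To our knowledge, the $\sigma$-moderateness of all solutions has remained open for general $\psi$ even in a ball, and for $\Delta u=u^2$ in general Lipschitz domains.

\subsection{Main results}
The following assumption is in force throughout. The function $\psi$ need not have the form \eqref{eq:bm}.

\begin{asp}\label{asp}
The function $\psi\in C^1([0,\infty))$ is convex and $\psi(0)=0$.
There are constants $1<p\leq p'<\infty$ and $\lambda_0>0$ such that $\psi(\lambda_0)>0$ and
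\[
 p\,\psi(\lambda)\leq\lambda\psi'(\lambda)\leq p'\psi(\lambda),\quad\lambda\geq\lambda_0.
\]
\end{asp}

For a branching mechanism, only the lower bound is a restriction.
It holds if $\rho>0$, or if $\psi$ is regularly varying at infinity with index greater than $1$.
Nothing is required of the large jumps, and $\alpha$ may have either sign.
In particular, the OU generator with $\psi(\lambda)=-\alpha\lambda+\eta\lambda^{1+\beta}$, the basic example of \cite{RSSZ}, is covered.

\begin{thm}\label{thm:main}
Every solution of \eqref{eq:main} is $\sigma$-moderate.
\end{thm}

For the next two results we assume $\psi'(0)\geq0$.
Fix $x_0\in D$. Let $G$ be the Green function of $L$ in $D$ with respect to $m(dx):=\varphi(x)dx$, and let $K(x,\omega)$, $\omega\in\partial D$, be the Martin kernel normalized at $x_0$.
Write $K\sigma:=\int K(\cdot,\omega)\sigma(d\omega)$.
The least harmonic majorant of a moderate solution $v$ is $K\sigma_v$ for a unique finite measure $\sigma_v$ on $\partial D$.
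Let $\tau$ be the exit time of $\xi$ from $D$, and let $\Pi^\omega_{x_0}$ be the Doob transform of the killed diffusion by $K(\cdot,\omega)$.
Following \cite{DK98}, the \emph{fine trace} of a solution $u$ is the pair $(\Gamma_u,\nu_u)$ given by
\begin{align*}
 \Gamma_u&:=\Big\{\omega\in\partial D:\int_0^\tau\psi'(u(\xi_t))\,dt=\infty\quad\Pi^\omega_{x_0}\text{-a.s.}\Big\},\\
 \nu_u(B)&:=\sup\{\sigma_v(B\setminus\Gamma_u): v\text{ is a moderate solution},\ v\leq u\}.
\end{align*}

\begin{cor}\label{cor:trace}
Suppose that $\psi'(0)\geq0$.
Every solution $u$ is the supremum of the moderate solutions $v$ such that $\sigma_v\leq\nu_u$ on $\partial D\setminus\Gamma_u$.
In particular, two solutions with the same fine trace are equal.
\end{cor}

A compact set $F\subset\partial D$ is \emph{removable} if $0$ is the only solution that tends to $0$ at every point of $\partial D\setminus F$.
No growth restriction near $F$ is imposed.
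For powers in smooth domains, the following criterion goes back to \cite{LG95,DK96,MV98b}.

\begin{cor}\label{cor:rem}
Suppose that $\psi'(0)\geq0$.
A compact set $F\subset\partial D$ is not removable if and only if it carries a non-zero finite measure $\sigma$ with
\begin{equation}\label{eq:fin}
 \int_DG(x_0,x)\,\psi(K\sigma(x))\,m(dx)<\infty.
\end{equation}
\end{cor}

Finally we answer the probabilistic question.

\begin{thm}\label{thm:prob}
Let $\psi$ be a branching mechanism with $\alpha\leq0$, and let $f_n$ be bounded non-negative Borel functions on $\partial D_n$.
Suppose that, for every $x\in D$, $X_{D_n}(f_n)$ converges in $\mathbb P_{\delta_x}$-probability to a limit $Z\in[0,\infty]$.
Then there are functions $0\leq h_1\leq h_2\leq\cdots$ on $D$ with $(L+\alpha)h_k=0$ such that, under each $\mathbb P_{\delta_x}$,
\begin{enumerate}
\item $(X_{D_n}(h_k))_{n:\,x\in D_n}$ is a uniformly integrable martingale for each $k$;
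\item the limits $H^k_\infty$ of these martingales increase to $Z$ almost surely.
\end{enumerate}
\end{thm}

This applies, for example, to a supercritical super-OU process satisfying Assumption \ref{asp} and conditioned on extinction.

\begin{rem}
The constant $p'$ is used only in Lemma \ref{lem:KO}.
The conclusion of that lemma is classical for $\psi(\lambda)=e^\lambda-1$, so Theorem \ref{thm:main} and its corollaries hold for this function too.
The condition $p>1$ is essential to our proof, and mechanisms that grow like $\lambda(\log\lambda)^a$ are not covered.
We also do not study fluctuations around the limits $H^k_\infty$.
\end{rem}

\subsection{An outline of the methodology}
Let $u_*$ be the supremum of the moderate solutions below $u$.
The difference $w=u-u_*$ solves a linear equation $Lw=Vw$ with $V=O(\delta^{-2})$.
By Ancona's theory \cite{Anc}, $w$ is represented by a measure $\nu$ on $\partial D$, and we must show that $\nu=0$.
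The use of Ancona's theory for this problem is due to Marcus \cite{Mar12}; see also \cite{AM}.
The use of singular boundary points in the first step below follows \cite{DK98}.

First, the maximality of $u_*$ forces $\nu$ to be carried by points where $V$ is singular.
It follows that every moderate solution with boundary measure $\sigma\ll\nu$ lies below $u_*$.
The superlinearity of $\psi$ then shows that the supremum $U$ of these solutions is a Green potential for $L-V$.

Second, we prove a lower bound for $U$ in terms of $\nu$ that is uniform over all scales.
This replaces the capacitary estimates of the earlier proofs.
If $G^V$ denotes the Green function of $L-V$, then H\"older's inequality gives
\[
 \int_DG(z,y)\Big(\frac{G^V(z,y)}{G(z,y)}\Big)^pV(y)w(y)\,m(dy)\leq\frac{w(z)}{p-1},
\]
although the integral with exponent $1$ in place of $p$ may diverge.
We convert this into an energy bound for $\nu$ by averaging over cones, in the manner of Wolff's inequality \cite{HW}.
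A related principle, that a suitable hitting distribution has finite energy, appears in \cite{LG95,Lyo}.

Third, we average over thin layers along $\partial D$.
The averages of a Green potential tend to $0$, whereas the lower bound keeps the averages of $U$ above a multiple of $\nu(\partial D)$.
Hence $\nu=0$.

Subsection \ref{sec:sub} contains the elementary nonlinear facts.
Subsections \ref{sec:green} and \ref{sec:layer} contain the linear estimates, and Subsection \ref{sec:energy} the energy bound.
The main results are proved in Section \ref{sec:proofs}.

\section{Preliminaries}
\subsection{Subsolutions and moderate solutions}\label{sec:sub}
Differential inequalities for continuous functions are understood in the sense of distributions.
A \emph{subsolution} is a continuous $v\geq0$ with $Lv\geq\psi(v)$; supersolutions are defined by the reverse inequality.
We use Kato's inequality in the following form: if $v$ is continuous, $F$ is locally bounded and $Lv\geq F$ on $\{v>0\}$, then $Lv^+\geq F\mathbf 1_{\{v>0\}}$.
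Thus the maximum of two subsolutions is a subsolution, and the minimum of two supersolutions is a supersolution.
By interior elliptic estimates, a locally bounded family of solutions is locally equicontinuous, and its pointwise limits are solutions.
In particular, the supremum of a locally bounded, upward directed family of solutions is a solution, and is the limit of an increasing sequence from the family.

\begin{lem}\label{lem:least}
If a subsolution $v$ lies below some supersolution, then there is a solution $[v]\geq v$ that lies below every supersolution dominating $v$.
If $v$ also has a harmonic majorant, then $[v]$ is moderate.
\end{lem}
\begin{proof}
Monotone iteration started from $v$ gives a solution $v_n\geq v$ in $D_n$, with boundary values $v$, that lies below every supersolution dominating $v$ on $\overline{D_n}$.
Hence $v_n\leq v_{n+1}$ in $D_n$, and we take $[v]:=\lim v_n$.
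If $h\geq v$ is harmonic, then $h+\lambda_0$ is a supersolution, so $[v]\leq h+\lambda_0$.
\end{proof}

The next lemma is the Keller-Osserman bound.

\begin{lem}\label{lem:KO}
There is a constant $a$ such that $\psi'(u(x))\leq ar^{-2}$ whenever $u$ is a solution in a ball $B(x,r)\subset D$.
\end{lem}
\begin{proof}
We may assume that $u$ is continuous on the closed ball.
For $\lambda\geq\lambda_0$ put $b(y):=\lambda(1-|y-x|^2/r^2)^{-2/(p-1)}$.
Differentiation gives $Lb\leq C\lambda r^{-2}(b/\lambda)^p$, with $C$ depending only on $L$, $D$ and $p$.
Assumption \ref{asp} gives $\psi(b)\geq\psi(\lambda)(b/\lambda)^p$.
Take the least $\lambda\geq\lambda_0$ with $\psi(\lambda)/\lambda\geq Cr^{-2}$.
Then $b$ is a supersolution that blows up on the boundary of the ball.
Since $\psi$ increases on $[\lambda_0,\infty)$, the maximum principle gives $u\leq b$.
Hence $\psi'(u(x))\leq\psi'(\lambda)\leq p'\max\{\psi(\lambda_0)/\lambda_0,Cr^{-2}\}$.
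\end{proof}

Let $u$ be a solution. By Lemma \ref{lem:least}, the moderate solutions below $u$ form an upward directed family.
Their supremum $u_*$ is therefore a $\sigma$-moderate solution, and
\begin{equation}\label{eq:max}
 v\leq u_*\quad\text{for every subsolution $v\leq u$ that has a harmonic majorant.}
\end{equation}
Put
\begin{equation}\label{eq:V}
 w:=u-u_*,\qquad V:=\int_0^1\psi'(u_*+tw)\,dt.
\end{equation}
Then $V$ is continuous, $Lw=Vw$, and by convexity
\begin{equation}\label{eq:Vb}
 \psi'(u_*)\leq V\leq\psi'(u),\qquad\psi(w)\leq Vw.
\end{equation}

\begin{lem}\label{lem:max}
If $0\leq f\leq w$, $Lf=Vf$ and $f$ has a harmonic majorant, then $f=0$.
\end{lem}
\begin{proof}
Let $v_j\uparrow u_*$ be moderate solutions. Since $\psi'$ is non-decreasing,
\[
 \psi(v_j+f)-\psi(v_j)=f\int_0^1\psi'(v_j+tf)\,dt\leq Vf.
\]
So $v_j+f$ is a subsolution below $u$ with a harmonic majorant.
By \eqref{eq:max}, $v_j+f\leq u_*$. Let $j\to\infty$.
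\end{proof}

\subsection{Green functions and Martin kernels}\label{sec:green}
Let $\mathcal V$ be the class of continuous functions $V\geq0$ on $D$ with $\sup\delta^2V<\infty$.
In the rest of this section $V$ is an arbitrary element of $\mathcal V$.
We write $\lesssim$ and $\asymp$ for inequalities up to constants that may depend on $D,L,x_0,V,\psi$ and on constants fixed earlier, but not on points or scales.

A function $f$ is \emph{$V$-harmonic} if $Lf=Vf$, and \emph{$V$-subharmonic} if $Lf\geq Vf$.
Let $G^V\leq G$ be the symmetric Green function of $L-V$ with respect to $m$, so that
\[
 G^VF(x):=\int_DG^V(x,y)F(y)\,m(dy)=\Pi_x\Big[\int_0^\tau e^{-\int_0^tV(\xi_s)ds}F(\xi_t)\,dt\Big].
\]
Let $\tau_n$ be the exit time from $D_n$.
If $f\geq0$ is continuous and $F:=(V-L)f$ is non-negative and locally bounded, we have the Riesz decomposition
\begin{equation}\label{eq:riesz}
 f=G^VF+H^Vf,\qquad H^Vf(x):=\lim_{n\to\infty}\Pi_x\big[e^{-\int_0^{\tau_n}V(\xi_s)ds}f(\xi_{\tau_n})\big].
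\end{equation}
The limit is decreasing. The function $H^Vf$ is $V$-harmonic and dominates every $V$-subharmonic minorant of $f$.
Taking $f=1$ gives $G^VV\leq1$.

We use the following theorem of Ancona \cite[Section 8]{Anc}; see \cite{Mar12,AM} for its use in the present context.
The weak coercivity required in \cite{Anc} follows from Hardy's inequality and $V\geq0$.

\begin{prop}\label{prop:anc}
Let $V\in\mathcal V$.
\begin{enumerate}
\item There are $r_0>0$ and $C\geq2$ with the following property.
If $\omega\in\partial D$, $r\leq r_0$, and $f_1,f_2$ are positive $V$-harmonic functions in $D\cap B(\omega,Cr)$ that vanish continuously on $\partial D\cap B(\omega,Cr)$, then
\[
 f_1(x)f_2(y)\leq Cf_1(y)f_2(x),\quad x,y\in D\cap B(\omega,r).
\]
\item The limit $K^V(x,\omega):=\lim_{y\to\omega}G^V(x,y)/G^V(x_0,y)$ exists and is continuous on $D\times\partial D$.
The map $\nu\mapsto K^V\nu:=\int K^V(\cdot,\omega)\nu(d\omega)$ is a bijection from the finite measures on $\partial D$ onto the non-negative $V$-harmonic functions.
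\end{enumerate}
\end{prop}

Since $D$ is Lipschitz, there is $\kappa\in(0,1)$ such that, for $x\in\overline D$ and $t>0$ with $\delta(x)\leq t\leq\operatorname{diam}D$, the set
\[
 \mathcal A(x,t):=\{y\in D:|y-x|\leq2t,\ \delta(y)\geq\kappa t/2\}
\]
contains a ball of radius $\kappa t/2$.
Put $\Lambda:=4/\kappa$. Every $y\in\mathcal A(x,t)$ satisfies $\delta(y)\leq3t$ and $|y-x|\leq\Lambda\delta(y)$.
Define
\[
 g_V:=1\wedge G^V(x_0,\cdot),\qquad t(x,y):=\max\{|x-y|,\delta(x),\delta(y)\},
\]
and, for $0<s\leq1$, let $k(s):=s^{2-d}$ if $d\geq3$ and $k(s):=1+\log(1/s)$ if $d=2$.
Harnack's inequality along chains of balls gives $g_V(y)\asymp g_V(y')$ whenever $|y-y'|\lesssim\delta(y)\wedge\delta(y')$.
We use this without further mention.

We also need three classical facts for $V=0$, which follow from the Carleson estimate and the exterior cone condition.
The function $G1$ tends to $0$ at $\partial D$. There is $\theta>0$ such that
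\begin{equation}\label{eq:holder}
 g_0(x)\lesssim g_0(y)\big(\delta(x)/\delta(y)\big)^\theta\quad\text{if }|x-y|\lesssim\delta(y).
\end{equation}
Finally,
\begin{equation}\label{eq:time}
 \int_{\{\delta\leq s\}}G(y,z)\,m(dz)\lesssim s^2,\quad y\in D,\ s>0,
\end{equation}
because from any point of $\{\delta\leq s\}$ the diffusion leaves $D$ within time $s^2$ with probability bounded below.

The next lemma is a standard consequence of the boundary Harnack principle; compare \cite{Bog,Mar19}.

\begin{lem}\label{lem:green}
Let $x,y\in D$ be distinct and let $\omega\in\partial D$. Then
\begin{align}
 G^V(x,y)&\asymp\frac{g_V(x)g_V(y)}{g_V(z)^2}\,t^{2-d}\,k\Big(\frac{|x-y|}t\Big),
 &&t=t(x,y),\ z\in\mathcal A(x,t),\label{eq:G}\\
 K^V(x,\omega)&\asymp\frac{g_V(x)}{g_V(z)^2}\,|x-\omega|^{2-d},
 &&z\in\mathcal A(x,|x-\omega|).\label{eq:K}
\end{align}
Put $q:=g_V/g_0$ and $R:=G^V/G\leq1$. Then
\begin{align}
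 &q(x)/q(y)\asymp R(y,x)\leq1&&\text{if }|x-y|\lesssim\delta(y),\label{eq:R}\\
 &K^V(y,\omega)\asymp g_V(y)^{-1}\delta(y)^{2-d},\quad K(y,\omega)\asymp q(y)K^V(y,\omega)&&\text{if }|y-\omega|\lesssim\delta(y).\label{eq:near}
\end{align}
\end{lem}
\begin{proof}
If $|x-y|\leq t/2$, then $\delta(x),\delta(y)\geq t/2$, and \eqref{eq:G} is the interior estimate $G^V(x,y)\asymp t^{2-d}k(|x-y|/t)$.
The upper bound holds because it holds for $G$.
The lower bound holds because $V\lesssim t^{-2}$ on a ball of radius $3t/4$ containing both points.

Let $|x-y|>t/2$, and fix a small constant $\eta>0$.
If $\delta(x)\geq\eta t/2$, put $x':=x$.
Otherwise apply Proposition \ref{prop:anc}(1) to $G^V(\cdot,y)$ and $G^V(x_0,\cdot)$, with $r=\eta t$, at a boundary point nearest to $x$.
This gives a point $x'$ with $|x'-x|\leq2\eta t$, $\delta(x')\asymp t$ and $G^V(x,y)/g_V(x)\asymp G^V(x',y)/g_V(x')$.
Replace $y$ by a point $y'$ in the same way.
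By Harnack's inequality and the interior estimate, $G^V(x',y')\asymp t^{2-d}$ and $g_V(x')\asymp g_V(y')\asymp g_V(z)$.
This proves \eqref{eq:G}, and \eqref{eq:K} follows on letting $y\to\omega$.

In the situations of \eqref{eq:R} and \eqref{eq:near} we have $g_V(z)\asymp g_V(y)$ for the reference point $z$.
These estimates follow by comparing \eqref{eq:G} and \eqref{eq:K} with their versions for $V=0$.
\end{proof}

\subsection{Boundary layers and singular points}\label{sec:layer}
For $z\in D$ let $S(z):=\{\omega\in\partial D:|\omega-z|\leq\Lambda\delta(z)\}$.
For a finite measure $\nu$ on $\partial D$, the \emph{local part} of $K^V\nu$ is
\begin{equation}\label{eq:local}
 \ell_\nu(z):=\int_{S(z)}K^V(z,\omega)\,\nu(d\omega)\leq K^V\nu(z).
\end{equation}
For small $s>0$ and $F\geq0$ define
\[
 M_s(F):=s^{-2}\int_{E_s}g_V(z)F(z)\,m(dz),\qquad E_s:=\{z\in D:\kappa s/2\leq\delta(z)\leq2s\}.
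\]

\begin{lem}\label{lem:layer}
The following statements hold as $s\to0$.
\begin{enumerate}
\item If $F\geq0$ tends to $0$ at $\partial D$, then $M_s(F)\to0$.
\item For every open $O\subset\mathbb R^d$, $\liminf M_s(\mathbf 1_O\ell_\nu)\gtrsim\nu(O)$.
\item If $F\geq0$ and $G^VF(x_0)<\infty$, then $M_s(G^VF)\to0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1). Since $g_V\leq G(x_0,\cdot)$, \eqref{eq:time} gives $M_s(1)\lesssim1$.

(2). By \eqref{eq:near}, $g_V(z)\ell_\nu(z)\asymp s^{2-d}\nu(S(z))$ on $E_s$.
If $z\in\mathcal A(\omega,s)$, then $z\in E_s$ and $\omega\in S(z)$. Hence
\[
 M_s(\mathbf 1_O\ell_\nu)\gtrsim s^{-d}\int m(\mathcal A(\omega,s)\cap O)\,\nu(d\omega),
\]
and Fatou's lemma applies.

(3). For fixed $x$, we have $M_s(G^V(\cdot,x))\to0$ by (1).
Since $\int g_VF\,dm<\infty$, by dominated convergence it suffices to prove that
\begin{equation}\label{eq:3G}
 M_s(G^V(\cdot,x))\lesssim g_V(x)\quad\text{uniformly in $s$ and $x$.}
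\end{equation}
For $z\in E_s$ let $t=t(x,z)\geq\kappa s/2$ and $y\in\mathcal A(x,t)$. By \eqref{eq:G},
\begin{equation}\label{eq:int}
 \frac{g_V(z)G^V(z,x)}{g_V(x)}\asymp\Big(\frac{g_V(z)}{g_V(y)}\Big)^2t^{2-d}\,k\Big(\frac{|x-z|}t\Big).
\end{equation}
Here $|z-y|\lesssim\delta(y)$, so $g_V(z)/g_V(y)\lesssim g_0(z)/g_0(y)\lesssim(s/t)^\theta$ by \eqref{eq:R} and \eqref{eq:holder}.

If $|x-z|<t/2$, then $t\asymp s$.
As $k(|\cdot|)$ is locally integrable, these points contribute $O(1)$ to the integral of \eqref{eq:int} against $s^{-2}m(dz)$.

For the remaining points the factor $k$ is bounded.
Group them according to the integer $j$ with $2^{j-1}s<t\leq2^js$; this integer is bounded below.
By Harnack's inequality we may use a single point $y=y_j$ for each group.
On the $j$-th group, \eqref{eq:int} is at most a constant times
\[
 2^{-j\theta}\,\frac{g_0(z)}{g_0(y_j)}\,t^{2-d}\lesssim2^{-j\theta}G(y_j,z),
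\]
by \eqref{eq:G} with $V=0$.
By \eqref{eq:time}, this group contributes $O(2^{-j\theta})$. Summing over $j$ gives \eqref{eq:3G}.
\end{proof}

Parts (1) and (2) give the following familiar fact:
\begin{equation}\label{eq:supp}
 \text{if $K^V\nu$ vanishes continuously on $O\cap\partial D$, with $O$ open, then $\nu(O)=0$.}
\end{equation}
Now define the Borel function
\[
 c_V(\omega):=H^V[K(\cdot,\omega)](x_0)=\Pi^\omega_{x_0}\big[e^{-\int_0^\tau V(\xi_t)dt}\big]\in[0,1].
\]
The $V$-harmonic function $H^V[K(\cdot,\omega)]$ lies below $K(\cdot,\omega)$, so it vanishes on $\partial D\setminus\{\omega\}$.
By \eqref{eq:supp}, it equals $c_V(\omega)K^V(\cdot,\omega)$.
Integrating in $\omega$, we get for every finite measure $\sigma$
\begin{equation}\label{eq:sing}
 H^V(K\sigma)=K^V(c_V\sigma).
\end{equation}
In particular, if $c_V=0$ $\sigma$-a.e., then $0$ is the only non-negative $V$-subharmonic function below $K\sigma$.

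\subsection{An energy estimate}\label{sec:energy}
In this subsection we assume that $\psi'(0)\geq0$, so that $\psi$ is non-decreasing. Assumption \ref{asp} then gives
\begin{equation}\label{eq:scale}
 \psi(t\lambda)\leq t^p\psi(\lambda)+\psi(\lambda_0),\quad0\leq t\leq1,\ \lambda\geq0.
\end{equation}

\begin{lem}\label{lem:gain}
If $f\geq0$ is $V$-harmonic, then for all $z\in D$,
\[
 \int_DG(z,y)R(z,y)^pV(y)f(y)\,m(dy)\leq\frac{f(z)}{p-1}.
\]
\end{lem}
\begin{proof}
H\"older's inequality in the Feynman-Kac formula gives
\[
 G^VF\leq(G^{pV}F)^{1/p}(GF)^{1-1/p},\quad F\geq0.
\]
Letting $F\,dm$ concentrate at $y\neq z$, we obtain $G(z,y)R(z,y)^p\leq G^{pV}(z,y)$.
Since $(pV-L)f=(p-1)Vf$, the decomposition \eqref{eq:riesz} for the potential $pV$ gives $(p-1)G^{pV}(Vf)\leq f$.
\end{proof}

\begin{prop}\label{prop:energy}
Let $V\in\mathcal V$, and suppose that $w=K^V\nu$ satisfies $\psi(w)\leq Vw$.
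There is $\varepsilon>0$ with the following property.
For every $z\in D$ with $\ell_\nu(z)>0$, there are a positive multiple $\sigma$ of $\nu|_{S(z)}$ that satisfies \eqref{eq:fin}, and a subsolution $v\leq K\sigma$, such that
\[
 v(z)\geq\frac\varepsilon2\,\ell_\nu(z)-\psi(\lambda_0)\,G1(z).
\]
\end{prop}
\begin{proof}
Write $r:=\delta(z)$, $\ell:=\ell_\nu(z)$, $\nu_z:=\nu|_{S(z)}$ and $f:=K^V\nu_z$.
Then $f(z)=\ell$. Since $f\leq w$ and $\psi(\lambda)/\lambda$ is non-decreasing, $\psi(f)\leq Vf$.
Let $h$ be the multiple of $K\nu_z$ with $h(z)=\ell$. By \eqref{eq:near},
\begin{equation}\label{eq:h}
 h\asymp q(z)^{-1}K\nu_z.
\end{equation}
All constants below are independent of $z$.

\emph{Step 1.} We show that there is $N$ such that $h\leq\ell/4$ on $D\setminus\Omega$, where $\Omega:=D\cap B(z,Nr)$.

Let $\omega\in S(z)$ and $|x-z|\geq2\Lambda r$. Put $t:=|x-\omega|$ and take $y\in\mathcal A(x,t)$.
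Both $x$ and $z$ are within distance $O(\delta(y))$ of $y$. By \eqref{eq:K} and \eqref{eq:holder},
\[
 \frac{K(x,\omega)}{K(z,\omega)}\asymp\frac{g_0(x)}{g_0(y)}\,\frac{g_0(z)}{g_0(y)}\Big(\frac rt\Big)^{d-2}\lesssim\Big(\frac rt\Big)^\theta.
\]
As $t\geq|x-z|/2$, a sufficiently large $N$ will do.

\emph{Step 2.} We bound $h$ on $\Omega$ by an average over a cone. For $x\in\Omega$ put
\begin{gather*}
 \mathcal C(x):=\{y\in D:|y-x|\leq\Lambda\delta(y),\ \delta(y)\leq3(N+\Lambda)r\},\\
 Q(x,dy):=c\,\mathbf 1_{\mathcal C(x)}(y)\Big(\frac{\delta(x)}{\delta(y)}\Big)^\theta\frac{m(dy)}{\delta(y)^d}.
\end{gather*}
On $\mathcal C(x)$ we have $\delta(x)\leq(1+\Lambda)\delta(y)$, and the part where $\delta(y)\asymp2^j\delta(x)$ has $Q$-mass $O(c2^{-j\theta})$.
So we can fix $c>0$ such that every $Q(x,\cdot)$ has mass at most $1$.
We claim that there is $C_1$ with
\begin{equation}\label{eq:cone}
 h(x)\leq C_1\int R(z,y)f(y)\,Q(x,dy),\quad x\in\Omega.
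\end{equation}

Let $\omega\in S(z)$ and $t:=|x-\omega|\leq(N+\Lambda)r$.
Then $\mathcal A(x,t)\subset\mathcal C(x)$.
For $y\in\mathcal A(x,t)$ we have $|y-\omega|\lesssim\delta(y)$, so \eqref{eq:K}, \eqref{eq:holder} and \eqref{eq:near} give
\[
 K(x,\omega)\asymp\frac{g_0(x)}{g_0(y)}K(y,\omega)\lesssim\Big(\frac{\delta(x)}{\delta(y)}\Big)^\theta q(y)K^V(y,\omega).
\]
Averaging over $\mathcal A(x,t)$, whose volume is of order $t^d\asymp\delta(y)^d$, we get
\[
 K(x,\omega)\lesssim\int q(y)K^V(y,\omega)\,Q(x,dy).
\]
Now integrate against $\nu_z(d\omega)$ and use \eqref{eq:h}.
For $y\in\mathcal C(x)$ we have $|y-z|\lesssim r$, so $q(y)/q(z)\asymp R(z,y)$ by \eqref{eq:R}.
This proves \eqref{eq:cone}.

\emph{Step 3.} We show that there is $C_2$ such that, for $0<\varepsilon\leq1/C_1$,
\begin{equation}\label{eq:energy}
 G\big(\mathbf 1_\Omega\psi(\varepsilon h)\big)(z)\leq C_2\varepsilon^p\ell+\psi(\lambda_0)\,G1(z).
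\end{equation}
Since $\psi$ is convex and $\psi(0)=0$, Jensen's inequality applies to the sub-probability measure $Q(x,\cdot)$.
Together with \eqref{eq:cone} and \eqref{eq:scale}, it gives
\begin{equation}\label{eq:jensen}
 \psi(\varepsilon h(x))\leq(C_1\varepsilon)^p\int R(z,y)^pV(y)f(y)\,Q(x,dy)+\psi(\lambda_0),\quad x\in\Omega.
\end{equation}
For $|x-z|\lesssim r$, \eqref{eq:G} reads
\[
 G(z,x)\asymp\frac{g_0(x)}{g_0(z)}\,r^{2-d}\,k\Big(1\wedge\frac{|x-z|}r\Big).
\]
The average of the last factor over any ball is at most a constant times its value at the center.
Also $g_0(x)\lesssim g_0(y)$ when $|x-y|\leq\Lambda\delta(y)$.
Hence, for $y$ with $|y-z|\lesssim r$,
\[
 \delta(y)^{-d}\int_{D\cap B(y,\Lambda\delta(y))}G(z,x)\,m(dx)\lesssim G(z,y).
\]
It follows that $\int_\Omega G(z,x)Q(x,dy)\,m(dx)\lesssim G(z,y)\,m(dy)$ as measures in $y$.
Integrating \eqref{eq:jensen} against $G(z,x)m(dx)$ over $\Omega$ and applying Lemma \ref{lem:gain}, we obtain \eqref{eq:energy}.

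\emph{Step 4.} Fix $\varepsilon\leq1/C_1$ with $C_2\varepsilon^{p-1}\leq1/4$, and define $\sigma$ by $K\sigma=\varepsilon h$.
By Steps 1 and 3, the potential $G\psi(K\sigma)$ is finite at $z$.
Since $\psi(K\sigma)$ is locally bounded, this potential is finite and continuous in $D$, which gives \eqref{eq:fin}. Put
\[
 v:=\Big(\varepsilon h-\frac{\varepsilon\ell}4-G\big(\mathbf 1_\Omega\psi(\varepsilon h)\big)\Big)^+\leq K\sigma.
\]
By Step 1, $\{v>0\}\subset\Omega$, and on this set $Lv=\psi(\varepsilon h)\geq\psi(v)$.
So $v$ is a subsolution.
The lower bound for $v(z)$ follows from \eqref{eq:energy}.
\end{proof}

\section{Proofs of main results}\label{sec:proofs}
\subsection{Every solution is $\sigma$-moderate}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u$ be a solution, and define $u_*$, $w$ and $V$ as in \eqref{eq:V}. We must show that $w=0$.
In Steps 1--4 we assume that $\psi'(0)\geq0$.
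Then $V\in\mathcal V$ by \eqref{eq:Vb} and Lemma \ref{lem:KO}, so $w=K^V\nu$ for a finite measure $\nu$.

\emph{Step 1.} We show that $c_V=0$ $\nu$-a.e.
By \eqref{eq:sing}, the $V$-harmonic function $f:=K^V(c_V\nu)$ lies below $K\nu$. It also lies below $w$.
Lemma \ref{lem:max} gives $f=0$, and so $\int c_V\,d\nu=f(x_0)=0$.

\emph{Step 2.} Let $\mathcal S$ be the set of solutions $v$ such that $v\leq K\sigma$ for some finite measure $\sigma\ll\nu$.
We show that every $v\in\mathcal S$ satisfies $v\leq u_*$.
On $\{v>u\}$, convexity and \eqref{eq:Vb} give
\[
 L(v-u)=\psi(v)-\psi(u)\geq\psi'(u)(v-u)\geq V(v-u).
\]
Thus $(v-u)^+$ is $V$-subharmonic and lies below $K\sigma$.
By Step 1 and \eqref{eq:sing}, it vanishes.
So $v$ is a moderate solution below $u$, and $v\leq u_*$.

Non-negative harmonic functions are supersolutions, so $\mathcal S$ is upward directed by Lemma \ref{lem:least}.
Its supremum $U\leq u_*$ is therefore the limit of an increasing sequence $v_j\in\mathcal S$.

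\emph{Step 3.} We show that $U=G^VF$ for some $F\geq0$.
Let $v\in\mathcal S$. By Step 2, $\psi(v)\leq v\psi'(v)\leq Vv$.
Moreover $H^Vv\leq H^V(K\sigma)=0$. So \eqref{eq:riesz} gives
\begin{equation}\label{eq:pot}
 v=G^V\big(Vv-\psi(v)\big).
\end{equation}
Where $v\geq\lambda_0$, Assumption \ref{asp} gives $\psi(v)\leq v\psi'(v)/p\leq Vv/p$. Hence, everywhere in $D$,
\[
 Vv\leq\frac p{p-1}\big(Vv-\psi(v)\big)+\lambda_0V.
\]
Apply $G^V$ with $v=v_j$, and use \eqref{eq:pot} and $G^VV\leq1$. Monotone convergence gives
\[
 G^V(VU)\leq\frac p{p-1}\,U+\lambda_0<\infty.
\]
Since $0\leq Vv_j-\psi(v_j)\leq VU$, we may pass to the limit in \eqref{eq:pot} by dominated convergence.
This gives $U=G^VF$ with $F:=VU-\psi(U)\geq0$.

\emph{Step 4.} By \eqref{eq:Vb}, Proposition \ref{prop:energy} applies to $w$.
If $v\leq K\sigma$ is one of the subsolutions it provides, then $[v]\leq K\sigma$, so $[v]\in\mathcal S$ and $v\leq U$. Therefore
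\[
 \frac\varepsilon2\,\ell_\nu\leq U+\psi(\lambda_0)\,G1\quad\text{in }D.
\]
Apply $M_s$ to both sides and let $s\to0$.
By Step 3 and Lemma \ref{lem:layer}(1),(3), the right-hand side tends to $0$.
By Lemma \ref{lem:layer}(2), $\nu(\partial D)=0$. Thus $w=0$.

\emph{Step 5.} We remove the assumption $\psi'(0)\geq0$.
Put $\widetilde\psi(\lambda):=\psi(\lambda_0+\lambda)-\psi(\lambda_0)$.
This function satisfies Assumption \ref{asp} with other constants, $\widetilde\psi'(0)>0$, and $\widetilde\psi\geq\psi$ by convexity.
For the equation $Lv=\widetilde\psi(v)$, the function $u$ is a supersolution.
The function $(u-\lambda_0)^+$ is a subsolution of the same equation, because $\psi(\lambda_0)>0$.
So this equation has a solution $\widetilde u$ with $(u-\lambda_0)^+\leq\widetilde u\leq u$.

By Steps 1--4, $\widetilde u$ is an increasing limit of moderate solutions of that equation.
Each of them is a subsolution of \eqref{eq:main} below $u$, and hence lies below $u_*$ by \eqref{eq:max}.
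Therefore $w=u-u_*\leq u-\widetilde u\leq\lambda_0$.
Lemma \ref{lem:max} with $f=w$ now gives $w=0$.
\end{proof}

\subsection{Fine traces and removable sets}
In this subsection $\psi'(0)\geq0$.
By \eqref{eq:riesz} with $V=0$, a moderate solution satisfies $v=K\sigma_v-G\psi(v)$, and a subharmonic function lying below a finite Green potential is non-positive.
If $v,v'$ are moderate solutions, then $(v-v')^+$ is subharmonic and is at most $K(\sigma_v-\sigma_{v'})^++G\psi(v')$. Hence
\begin{equation}\label{eq:comp}
 (v-v')^+\leq K(\sigma_v-\sigma_{v'})^+.
\end{equation}
Also, $v\leq v'$ implies $K\sigma_v\leq K\sigma_{v'}$, and so $\sigma_v\leq\sigma_{v'}$.

\begin{proof}[Proof of Corollary \ref{cor:trace}]
In this proof let $V:=\psi'(u)\in\mathcal V$. Then $\Gamma_u=\{c_V=0\}$.

\emph{Step 1.} Let $v\leq u$ be a moderate solution and put $f:=K^V(c_V\sigma_v)\leq K\sigma_v$.
On $\{f>v\}$ we have $L(f-v)=Vf-\psi(v)\geq0$.
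So $(f-v)^+$ is subharmonic and lies below $G\psi(v)$, which gives $f\leq v$.
In particular $\int c_V\,d\sigma_v\leq u(x_0)$.
The moderate solutions below $u$ are upward directed, so $\nu_u$ is a measure with $\int c_V\,d\nu_u\leq u(x_0)$.
Choose an increasing sequence of moderate solutions $v_j\leq u$ with $\int c_V\,d\sigma_{v_j}\uparrow\int c_V\,d\nu_u$.
Since $c_V>0$ off $\Gamma_u$, the measure $\nu_u$ is $\sigma$-finite and $\sigma_{v_j}\uparrow\nu_u$ on $\partial D\setminus\Gamma_u$.

\emph{Step 2.} Let $v$ be a moderate solution with $\sigma_v\leq\nu_u$ off $\Gamma_u$.
By \eqref{eq:comp}, $(v-u)^+\leq K(\sigma_v-\sigma_{v_j})^+$ for each $j$.
Letting $j\to\infty$, we get $(v-u)^+\leq K(\sigma_v|_{\Gamma_u})$.
The function $(v-u)^+$ is $V$-subharmonic by convexity, so it vanishes by \eqref{eq:sing}. Thus $v\leq u$.

Conversely, every moderate solution $v\leq u$ satisfies $\sigma_v\leq\nu_u$ off $\Gamma_u$ by definition.
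So the family in the statement consists exactly of the moderate solutions below $u$.
By Theorem \ref{thm:main}, its supremum is $u$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rem}]
Suppose that $\sigma\neq0$ is carried by $F$ and satisfies \eqref{eq:fin}.
Then $v:=(K\sigma-G\psi(K\sigma))^+$ is a subsolution.
It is non-zero, since a positive harmonic function cannot lie below a finite Green potential.
So $[v]\leq K\sigma$ is a non-zero solution that vanishes on $\partial D\setminus F$.

Conversely, let $u\neq0$ be a solution that vanishes on $\partial D\setminus F$.
Put $V:=\int_0^1\psi'(tu)\,dt\in\mathcal V$. Then $Lu=\psi(u)=Vu$.
So $u=K^V\nu$ with $\nu\neq0$, and $\nu$ is carried by $F$ by \eqref{eq:supp}.
Apply Proposition \ref{prop:energy} with $w=u$ at any point $z$ with $\ell_\nu(z)>0$.
Such a point exists by Lemma \ref{lem:layer}(2).
\end{proof}

\subsection{Limits of linear functionals}\label{sec:prob}
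Let $\psi$ be a branching mechanism with $\alpha\leq0$.
We recall the properties of exit measures that we need from \cite[Chapters 3, 4 and 8]{Dyn02}.
Let $\mu$ be a finite measure with compact support in $D_n$.
Under $\mathbb P_\mu$, $X_{D_n}$ is a finite random measure on $\partial D_n$, and for bounded Borel $f\geq0$,
\[
 \mathbb P_\mu\big[e^{-X_{D_n}(f)}\big]=e^{-\mu(\mathcal U_nf)},\qquad
 \mathbb P_\mu[X_{D_n}(f)]=\int\Pi_x\big[e^{\alpha\tau_n}f(\xi_{\tau_n})\big]\,\mu(dx).
\]
Here $\mathcal U_nf$ is a solution in $D_n$, and $\mathcal U_nv=v$ in $D_n$ if $v$ is a solution in $D$.
For $j<n$, the conditional law of $X_{D_n}$ given $\mathscr F_j:=\sigma(X_{D_i}:i\leq j)$ is its law under $\mathbb P_{X_{D_j}}$.

Consequently, if $v$ is a solution in $D$, then $e^{-X_{D_n}(v)}$ is a bounded martingale.
So $Z_v:=\lim_nX_{D_n}(v)\in[0,\infty]$ exists almost surely, and
\begin{equation}\label{eq:sbv}
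 \mathbb P_{\delta_x}[e^{-Z_v}\mid\mathscr F_j]=e^{-X_{D_j}(v)},\qquad\mathbb P_{\delta_x}[e^{-Z_v}]=e^{-v(x)}.
\end{equation}
Here and below, only indices with $x\in D_j$ are considered.

\begin{proof}[Proof of Theorem \ref{thm:prob}]
\emph{Step 1.} We show that $Z=Z_u$ for a solution $u$.
By hypothesis, $\mathcal U_nf_n(x)\to u(x):=-\log\mathbb P_{\delta_x}[e^{-Z}]$ for every $x\in D$.
Since $\psi'(\lambda)\to\infty$ as $\lambda\to\infty$, Lemma \ref{lem:KO} shows that these functions are locally uniformly bounded.
So $u$ is a solution. Letting $n\to\infty$ in
\[
 \mathbb P_{\delta_x}\big[e^{-X_{D_n}(f_n)}\mid\mathscr F_j\big]=e^{-X_{D_j}(\mathcal U_nf_n)}
\]
gives $\mathbb P_{\delta_x}[e^{-Z}\mid\mathscr F_j]=e^{-X_{D_j}(u)}$.
Letting $j\to\infty$ gives $Z=Z_u$ almost surely.

\emph{Step 2.} By Theorem \ref{thm:main}, there are moderate solutions $v_k\uparrow u$.
The variables $Z_{v_k}$ increase with $k$ and are at most $Z$.
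By \eqref{eq:sbv}, $\mathbb P_{\delta_x}[e^{-Z_{v_k}}]\to\mathbb P_{\delta_x}[e^{-Z}]$.
Hence $Z_{v_k}\uparrow Z$ almost surely.

\emph{Step 3.} We have $(L+\alpha)v_k=\psi(v_k)+\alpha v_k\geq0$.
So $\Pi_x[e^{\alpha\tau_n}v_k(\xi_{\tau_n})]$ increases with $n$.
Its limit $h_k(x)$ is finite, because $\alpha\leq0$ and $v_k$ has a harmonic majorant.
Moreover $(L+\alpha)h_k=0$, $h_k\geq v_k$, and $h_k$ increases with $k$.

The process $X_{D_n}(h_k)$ is a non-negative martingale with mean $h_k(x)$.
Its limit satisfies $H^k_\infty\geq Z_{v_k}$ and $\mathbb P_{\delta_x}[H^k_\infty]\leq h_k(x)$.
On the other hand, Jensen's inequality in \eqref{eq:sbv} gives $\mathbb P_{\delta_x}[Z_{v_k}\mid\mathscr F_j]\geq X_{D_j}(v_k)$, so
\[
 \mathbb P_{\delta_x}[Z_{v_k}]\geq\lim_{j\to\infty}\mathbb P_{\delta_x}[X_{D_j}(v_k)]=h_k(x).
\]
Thus $H^k_\infty=Z_{v_k}$ almost surely, and this variable has mean $h_k(x)$.
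The martingale is therefore uniformly integrable, and Step 2 completes the proof.
\end{proof}

\end{document}
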